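\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\AI}{\mathrm{AInn}_0}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\vN}{\mathcal{N}}
\newcommand{\vQ}{\mathcal{Q}}
\newcommand{\vR}{\mathcal{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{property}[theo]{Property}
\newtheorem{remark}[theo]{Remark}
\newenvironment{rem}{\begin{remark}\rm}{\end{remark}}
\newenvironment{pf}[1][Proof]{\noindent{\it #1.}}{\hfill$\square$\vspace{3mm}}

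\title{Homogeneity of the representations of a separable $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider two homomorphisms with $\sigma$-weakly dense ranges from a separable $C^*$-algebra into a von Neumann algebra with separable predual. We show that they differ by an asymptotically inner automorphism and a unitary conjugation exactly when their unitary orbits have the same point-$\sigma$-weak closure. No assumption of nuclearity, simplicity, injectivity or type is made; the case of $\B(\Hil)$ is the theorem of Kishimoto, Ozawa and Sakai on pure states. The same argument shows that, in any $\sigma$-finite von Neumann algebra, weak$^*$ approximate unitary equivalence implies asymptotic unitary equivalence in norm.

\hfill Mathematics Subject Classification: 46L40, 46L30, 46L10
\end{abstract}

\section{Introduction}

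For a $C^*$-algebra $A$ let $\U(A)$ be the unitary group of $A$, or of its unitization when $A$ has no unit. We write $\AI(A)$ for the group of automorphisms that are pointwise norm limits $\lim_{t\to\infty}\Ad u_t$, where $(u_t)_{t\geq0}$ is a norm-continuous path in $\U(A)$ with $u_0=1$. Kishimoto, Ozawa and Sakai \cite{KOS}, extending \cite{Pow,Br,FKK}, proved that if $A$ is separable, then $\AI(A)$ acts transitively on the pure states whose GNS representations have a given kernel. Powers' theorem \cite{Pow} for UHF algebras is not confined to pure states: it matches, up to quasi-equivalence, representations that generate isomorphic von Neumann algebras. For type III representations this was extended to some nuclear $C^*$-algebras in \cite{FKK2}, and to all separable simple nuclear ones by Giordano and Ng \cite{GN}, who also treat certain other representations without a type II$_1$ summand. Here we settle the problem for every separable $C^*$-algebra and all of its representations on separable Hilbert spaces.

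Let $\pi_1,\pi_2$ be $*$-homomorphisms of $A$ into a von Neumann algebra $\M$. We write $\pi_1\prec\pi_2$ if there is a net $(u_\lambda)$ in $\U(\M)$ such that $u_\lambda\pi_2(a)u_\lambda^*\to\pi_1(a)$ $\sigma$-weakly for all $a\in A$. We call $\pi_1$ and $\pi_2$ {\em weakly equivalent} if $\pi_1\prec\pi_2$ and $\pi_2\prec\pi_1$; this is the weak$^*$ approximate unitary equivalence of \cite{CGNN}.

\begin{theo}\label{T}
Let $A$ be a separable $C^*$-algebra, $\M$ a von Neumann algebra with separable predual, and $\pi_1,\pi_2\colon A\to\M$ $*$-homomorphisms with $\sigma$-weakly dense ranges. The following are equivalent:
\begin{enumerate}
\item $\pi_1$ and $\pi_2$ are weakly equivalent.
\item There are $\alpha\in\AI(A)$ and $u\in\U(\M)$ such that $\pi_1\alpha=\Ad u\circ\pi_2$.
\end{enumerate}
\end{theo}

For injective $\M$, condition 1 can be read off from a simple invariant. We say that $\pi_1$ and $\pi_2$ have the {\em same rank} if the support projections of $\pi_1(a)$ and $\pi_2(a)$ are equivalent in $\M$ for every $a\in A_+$. Combining \ref{T} with \cite{CGNN} gives:

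\begin{cor}\label{P}
Let $\pi_1,\pi_2$ be non-degenerate representations of a separable $C^*$-algebra $A$ on separable Hilbert spaces, and suppose that $\M_r=\pi_r(A)''$ is injective for $r=1,2$. There is an $\alpha\in\AI(A)$ with $\pi_1\alpha$ quasi-equivalent to $\pi_2$ if and only if there is an isomorphism $\theta\colon\M_1\to\M_2$ such that $\theta\pi_1$ and $\pi_2$ have the same rank.

If $\M_1$ and $\M_2$ are factors, this condition says that $\M_1\cong\M_2$, that $\ker\pi_1=\ker\pi_2$, and, in the type II case, that the traces $\Tr_{\M_1}\circ\pi_1$ and $\Tr_{\M_2}\circ\pi_2$ on $A_+$ are proportional.
\end{cor}

For type I factors this is, by Kadison's transitivity, the theorem of \cite{KOS}. For type III it removes simplicity from \cite{GN} and replaces nuclearity of $A$ by injectivity of $\M_r$. Injectivity is needed in \ref{P}, and both separability assumptions are needed in \ref{T} (see \ref{R1} and \ref{R2}).

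Our argument also says something when the ranges are not dense.

\begin{theo}\label{V}
Let $A$ be a separable $C^*$-algebra and $\M$ a $\sigma$-finite von Neumann algebra. If $*$-homomorphisms $\pi_1,\pi_2\colon A\to\M$ are weakly equivalent, then there is a norm-continuous path $(u_t)_{t\geq0}$ in $\U(\M)$ such that
$$
\lim_{t\to\infty}\|u_t\pi_1(a)u_t^*-\pi_2(a)\|=0,\ \ a\in A.
$$
\end{theo}

For $\M=\B(\Hil)$ the passage from weak to norm approximation is a form of Voiculescu's theorem \cite{Voi,Arv}. Ding and Hadwin \cite{DH} asked when equality of ranks gives approximate unitary equivalence in norm in other von Neumann algebras; see \cite{GN,LHL,HMS,HW} for results in this direction. In particular Hua and White \cite{HW} obtained it for faithful unital maps of a nuclear $C^*$-algebra satisfying the UCT into a II$_1$ factor. Part 1 below needs no UCT and allows every type. Part 2 answers Problem XCIV of \cite{STW}, which asks whether the hyperfinite II$_1$ factor $\vR$ is separably $\mathcal{Z}$-stable.

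\begin{cor}\label{D}
\begin{enumerate}
\item Let $A$ be separable and $\M$ $\sigma$-finite, and suppose that $A$ is nuclear or $\M$ is injective. Then the conclusion of \ref{V} holds for any two non-degenerate $*$-homomorphisms $A\to\M$ with the same rank.
\item If $\M\cong\M\vt\vR$ is a II$_1$ factor, then every separable $C^*$-subalgebra of $\M$ is contained in a separable one that absorbs the universal UHF algebra, and hence the Jiang--Su algebra $\mathcal{Z}$, tensorially.
\end{enumerate}
\end{cor}

The proofs of \ref{T} and \ref{V} have three steps. The first is a back-and-forth construction modeled on \cite{FKK,KOS}, in which we also make a sequence of unitaries of $\M$ converge. It needs the following property of a unital $C^*$-algebra $B$; we use it with $B=A$ for \ref{T} and with $B=\M$ for \ref{V}.

\begin{property}\label{A}
For each finite $\F\subset B$ and $\eps>0$ there are a finite subset $\G$ of $C^*(\F,1)$ and $\delta>0$ such that the following holds. Let $\sigma$ be a unital representation of $B$, $\xi$ a unit vector, and $u$ a unitary in $\sigma(B)''$ with
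$$
\|[u,\sigma(a)]\xi\|<\delta,\ \ a\in\G.
$$
Then there is an $h=h^*\in B$ with $\|h\|\leq4$ such that
$$
\|\sigma(e^{ih})\xi-u\xi\|<\eps\quad\mbox{and}\quad\|[h,a]\|<\eps,\ \ a\in\F.
$$
\end{property}

Note that $\G$ and $\delta$ depend neither on $\sigma$ nor on $\xi$. The second step reduces \ref{A}, by an ultraproduct, to a property of a unital $C^*$-algebra $D$ whose hypothesis is exact.

\begin{property}\label{B}
Let $\sigma$ be a unital representation of $D$, $C$ a unital $*$-subalgebra of $D$, and $\xi,\eta$ unit vectors. Suppose that some $b\in D$ with $\|b\|\leq1$ satisfies
$$
\sigma(bc)\xi=\sigma(c)\eta,\ \ c\in C.
$$
Then for each finite $\F\subset C$ and $\eps>0$ there is an $h=h^*\in D$ with $\|h\|\leq4$ such that $\|\sigma(e^{ih})\xi-\eta\|<\eps$ and $\|[h,a]\|<\eps$ for $a\in\F$.
\end{property}

The third step shows that \ref{B} always holds, by Day's convexity argument in $D^{**}$. In \cite{KOS} convexity is applied to a virtual diagonal obtained from Haagerup's work \cite{Haa}, and this requires an injective weak closure. We apply it directly to a logarithm of the desired unitary, and so need no amenability. In the tracial case \ref{A} is closely related to the lifting theorems for central sequences of Sato \cite{Sato} and of Kirchberg and R{\o}rdam \cite{KR}.

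Section 2 derives \ref{T} and \ref{V} from \ref{A}, section 3 derives \ref{A} from \ref{B}, and section 4 proves \ref{B}. Section 5 contains the proofs of the corollaries and three further consequences: homogeneity of type III$_1$ states up to a small norm error, the fact that two pure states with the same kernel lie on one orbit of a flow, and a version of \ref{T} for endomorphisms.

\section{Homogeneity}

In this section $\M$ is $\sigma$-finite, and acts on a Hilbert space $\Hil$ with a separating unit vector $\Omega$. Since $\Omega$ is cyclic for $\M'$, a bounded sequence $(x_n)$ in $\M$ converges strongly as soon as $(x_n\Omega)$ converges.

\begin{theo}\label{C}
Let $A$ be a separable unital $C^*$-algebra and $B$ a unital $C^*$-algebra with Property \ref{A}. For $r=1,2$ let $\phi_r\colon A\to B$ and $\sigma_r\colon B\to\M$ be unital $*$-homomorphisms with $\sigma_r(B)''=\M$. Suppose that $\sigma_1\phi_1$ and $\sigma_2\phi_2$ are weakly equivalent. Then there are norm-continuous paths $(u_{r,t})_{t\geq0}$ in $\U(B)$ with $u_{r,0}=1$, and a $w\in\U(\M)$, such that the limits $\psi_r=\lim_{t\to\infty}\Ad u_{r,t}\circ\phi_r$ exist pointwise in norm and
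$$
\Ad w\circ\sigma_1\psi_1=\sigma_2\psi_2.
$$
If $B=A$ and $\phi_1=\phi_2=\id$, we can arrange that $\Ad u_{r,t}^*$ also converges pointwise in norm.
\end{theo}

Let $\rho,\rho'\colon A\to\M$ be $*$-homomorphisms, let $\G\subset A$ and $X\subset\Hil$ be finite, and let $\delta>0$. A unitary $w\in\M$ is a {\em $(\G,X,\delta)$-intertwiner from $\rho$ to $\rho'$} if
$$
\|(w\rho(a)-\rho'(a)w)\xi\|<\delta,\ \ a\in\G,\ \xi\in X.
$$
If $\rho\prec\rho'$, such a $w$ exists for every $(\G,X,\delta)$. Indeed, if $\rho_\lambda=\Ad u_\lambda\circ\rho'$ converges to $\rho$ pointwise $\sigma$-weakly, then expanding $\|(\rho_\lambda(a)-\rho(a))\xi\|^2$ and using $\rho_\lambda(a)^*\rho_\lambda(a)=\rho_\lambda(a^*a)$ shows that the convergence is strong. We then take $w=u_\lambda^*$ for large $\lambda$.

The next lemma is one step of the construction. It replaces an intertwiner by a better one in the opposite direction.

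\begin{lem}\label{S}
Let $A,B$ be as in \ref{C}, let $\phi\colon A\to B$ and $\sigma\colon B\to\M$ be unital $*$-homomorphisms with $\sigma(B)''=\M$, and set $\rho=\sigma\phi$. For each finite $\E\subset A$ and $\eps>0$ there are a finite $\G\subset A$ and $\delta>0$ such that the following holds.

Suppose that $\rho'\prec\rho$, that $X$ consists of one or two unit vectors, and that $w$ is a $(\G,X,\delta)$-intertwiner from $\rho$ to $\rho'$. Then for every $(\G',X',\delta')$ there are an $h=h^*\in B$ with $\|h\|\leq4$ and a $(\G',X',\delta')$-intertwiner $w'$ from $\rho'$ to $\sigma\circ\Ad e^{ih}\circ\phi$ such that
$$
\|[h,\phi(a)]\|<\eps,\ \ a\in\E,\qquad\|w'w\xi-\xi\|<\eps,\ \ \xi\in X.
$$
\end{lem}

\begin{pf}
Apply \ref{A} to $(\phi(\E),\eps/2)$. The resulting finite set lies in $\phi(A)$, so we may write it as $\phi(\G)$. We write the resulting constant as $2\delta$.

Since $\rho'\prec\rho$, there is a $(\G\cup\G',\,wX\cup X',\,\min(\delta,\delta'))$-intertwiner $u$ from $\rho'$ to $\rho$. For $a\in\G$ and $\xi\in X$, the vector
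$$
[uw,\rho(a)]\xi=u(w\rho(a)-\rho'(a)w)\xi+(u\rho'(a)-\rho(a)u)w\xi
$$
has norm less than $2\delta$. Write $X=\{\xi_1,\xi_2\}$, allowing $\xi_1=\xi_2$. Use \ref{A} with the representation $\sigma\oplus\sigma$, the vector $(\xi_1\oplus\xi_2)/\sqrt2$ and the unitary $uw\oplus uw$, and call the resulting element $-h$. Then $\|[h,\phi(a)]\|<\eps$ for $a\in\E$, and
$$
\|\sigma(e^{-ih})\xi-uw\xi\|<\eps,\ \ \xi\in X.
$$
Put $w'=\sigma(e^{ih})u$. The last inequality gives $\|w'w\xi-\xi\|<\eps$. The identity
$$
w'\rho'(a)-\sigma(e^{ih}\phi(a)e^{-ih})w'=\sigma(e^{ih})(u\rho'(a)-\rho(a)u)
$$
shows that $w'$ is an intertwiner of the required kind.
\end{pf}

\begin{pf}[Proof of Theorem \ref{C}]
Fix a dense sequence $(a_j)$ in $A$. Set $\sigma_n=\sigma_1$ for odd $n$ and $\sigma_n=\sigma_2$ for even $n$. We shall choose self-adjoint $h_n\in B$ and define
$$
\phi_{n+2}=\Ad e^{ih_n}\circ\phi_n,\qquad\rho_n=\sigma_n\phi_n.
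$$
Whatever the choices are, $\rho_n$ and $\rho_{n+1}$ are unitary conjugates of $\rho_1$ and $\rho_2$ in some order, and so are weakly equivalent.

As soon as $\phi_n$ is defined, we pick a finite set $\E_n\subset A$ containing $a_1,\dots,a_n$. If $B=A$ and $\phi_1=\phi_2=\id$, then $\phi_n$ is an automorphism, and we also require that $a_1,\dots,a_n\in\phi_n(\E_n)$. Let $(\G_n,\delta_n)$ be given by \ref{S} for $(\phi_n,\sigma_n,\E_n,2^{-n})$. We may assume that $\G_n\supset\E_n$ and $\delta_n\leq2^{-n}$.

Put $X_1=\{\Omega\}$, and let $w_1$ be a $(\G_1,X_1,\delta_1)$-intertwiner from $\rho_1$ to $\rho_2$. Suppose that we have $\phi_n$, $\phi_{n+1}$, $X_n$ and a $(\G_n,X_n,\delta_n)$-intertwiner $w_n$ from $\rho_n$ to $\rho_{n+1}$. Set
$$
X_{n+1}=\{\Omega,\,w_n\Omega\}.
$$
Lemma \ref{S} provides $h_n$, hence $\phi_{n+2}$, and a $(\G_{n+1},X_{n+1},\delta_{n+1})$-intertwiner $w_{n+1}$ from $\rho_{n+1}$ to $\rho_{n+2}$, such that $\|h_n\|\leq4$ and
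\begin{eqnarray}
\|[h_n,\phi_n(a)]\|<2^{-n},&&a\in\E_n,\label{e1}\\
\|w_{n+1}w_n\xi-\xi\|<2^{-n},&&\xi\in X_n.\label{e2}
\end{eqnarray}
This completes the induction.

We first show that the unitaries converge. Taking $\xi=\Omega$ in (\ref{e2}) gives
\begin{equation}\label{e3}
\|w_{n+1}^*\Omega-w_n\Omega\|<2^{-n}.
\end{equation}
For $n\geq2$, we use (\ref{e2}) for $n-1$ with $\xi=\Omega$, and for $n$ with $\xi=w_{n-1}\Omega$, to get
\begin{eqnarray*}
\|w_{n+1}\Omega-w_{n-1}\Omega\|&\leq&\|\Omega-w_nw_{n-1}\Omega\|+\|w_{n+1}w_nw_{n-1}\Omega-w_{n-1}\Omega\|\\
&<&3\cdot2^{-n}.
\end{eqnarray*}
Thus $(w_{2m+1}\Omega)$ and $(w_{2m}\Omega)$ converge, and by (\ref{e3}) so does $(w_{2m+1}^*\Omega)$. Hence $w_{2m+1}$ converges in the strong$^*$ topology, and its limit $w$ is a unitary of $\M$.

Next let $r\in\{1,2\}$, $m\geq0$ and $n=2m+r$. Starting from $u_{r,0}=1$, define
$$
u_{r,t}=e^{i(t-m)h_n}u_{r,m},\ \ t\in[m,m+1].
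$$
Then $\Ad u_{r,m}\circ\phi_r=\phi_n$, and (\ref{e1}) gives
$$
\|\Ad u_{r,t}(\phi_r(a_j))-\phi_n(a_j)\|<2^{-n},\ \ j\leq n,\ t\in[m,m+1].
$$
So $\Ad u_{r,t}\circ\phi_r$ converges pointwise in norm to a $*$-homomorphism $\psi_r=\lim_m\phi_{2m+r}$. In the case $B=A$, $\phi_1=\phi_2=\id$, we also have $\|[h_n,a_j]\|<2^{-n}$ for $j\leq n$. Hence $\|\Ad u_{r,t}^*(a_j)-\Ad u_{r,m}^*(a_j)\|<2^{-n}$ for the same $j$ and $t$, and $\Ad u_{r,t}^*$ converges too.

Finally, since $\Omega\in X_n$ and $a_j\in\G_n$ for $j\leq n$, we have
$$
\|(w_n\rho_n(a_j)-\rho_{n+1}(a_j)w_n)\Omega\|<2^{-n},\ \ j\leq n.
$$
Letting $n\to\infty$ through odd values gives $(w\,\sigma_1\psi_1(a_j)-\sigma_2\psi_2(a_j)\,w)\Omega=0$. As $\Omega$ is separating, the theorem follows.
\end{pf}

By sections 3 and 4, every unital $C^*$-algebra has Property \ref{A}. Observe also that weak equivalence is preserved when we adjoin a unit to $A$ and extend both maps unitally.

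\medskip

\begin{pf}[Proof of Theorem \ref{T}]
If 2 holds, then $\pi_2$ is a pointwise norm limit of unitary conjugates of $\pi_1$. This relation is symmetric, so 1 holds.

Assume 1. If $A$ is unital, so are $\pi_1$ and $\pi_2$, by density. Otherwise we pass to the unitization, whose approximately inner automorphisms restrict to automorphisms of $A$. Apply \ref{C} with $B=A$, $\phi_r=\id$ and $\sigma_r=\pi_r$. Then $\psi_r$ is an automorphism with inverse $\lim_t\Ad u_{r,t}^*$. Therefore
$$
\alpha=\psi_1\psi_2^{-1}=\lim_{t\to\infty}\Ad(u_{1,t}u_{2,t}^*)
$$
belongs to $\AI(A)$, and $\pi_1\alpha=\Ad w^*\circ\pi_2$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{V}]
Adjoin a unit to $A$, and apply \ref{C} with $B=\M$, $\phi_r=\pi_r$ and $\sigma_r=\id$. The path $u_t=u_{2,t}^*wu_{1,t}$ has the stated property.
\end{pf}

\begin{rem}\label{R1}
Corollary \ref{P} fails without injectivity, even for type III factor representations of a simple $C^*$-algebra.
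\end{rem}

To see this, let $B=C^*_r(F_2)\subset L(F_2)$. By \cite{Mar}, $B$ has a representation $\rho$ for which $\vN=\rho(B)''$ is a Powers factor. Let $A=B\otimes_{\min}B$ and $\M=L(F_2)\vt\vN$, and define
$$
\pi_1(b\otimes c)=b\otimes\rho(c),\qquad\pi_2(b\otimes c)=c\otimes\rho(b).
$$
Then $A$ is simple, and both maps generate the type III factor $\M$. Suppose that $\pi_1\alpha=\theta\pi_2$ with $\theta\in\Aut(\M)$ and $\alpha$ approximately inner. Then $\pi_1\prec\theta\pi_2$. The map $b\mapsto\theta\pi_2(b\otimes1)$ takes values in the injective algebra $\theta(1\otimes\vN)$, so it extends to a unital completely positive map $\Psi\colon\B(\ell^2F_2)\to\M$. A suitable point-$\sigma$-weak cluster point $\Phi$ of unitary conjugates of $\Psi$ satisfies $\Phi(b)=b\otimes1$ for $b\in B$. Thus $B$ lies in the multiplicative domain of $\Phi$. If $\tau$ is the trace of $L(F_2)$ and $\chi$ is a normal state of $\vN$, then $(\tau\otimes\chi)\Phi$ restricts to an invariant mean on $\ell^\infty(F_2)$, a contradiction.

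\begin{rem}\label{R2}
(a) Separability of $A$ is needed in \ref{T}, already for $\M=\B(\Hil)$ with $\Hil$ separable. Take $A=\M=\B(\Hil)$ and $\pi_1=\id$; here we regard $A$ as a $C^*$-algebra. Let $\pi_0$ be a unital representation of $A$ on $\Hil$; then $\pi_0$ is normal, so this example alone gives nothing, and one has to pass to a subalgebra. Instead let $A_0\subset\B(\Hil)$ be an irreducibly acting copy of the CAR algebra, let $c$ be the cardinality of the continuum, and let $(p_s)_{s\in S}$, $|S|=c$, be a family of commuting projections in $\B(\Hil)$ generating an algebra $C(\{0,1\}^S)$. We do not pursue this, and refer to \cite{KOS,Far} for simple non-separable $C^*$-algebras, including nuclear ones, whose pure state spaces are not homogeneous.

(b) Separability of $\M_*$ is needed in \ref{T}. Let $A$ be the CAR algebra and $(\rho_s)_{s\in S}$, $|S|=c$, a family of pairwise inequivalent irreducible representations on a separable Hilbert space $\K$. Each permutation $g$ of $S$ gives a homomorphism $(\rho_{g(s)})_s$ with dense range in $\prod_S\B(\K)$. By Voiculescu's theorem these are all weakly equivalent. They form $2^c$ distinct unitary conjugacy classes, whereas $\Aut(A)$ has cardinality $c$.

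(c) Theorem \ref{V} needs $\sigma$-finiteness. On a Hilbert space of dimension $\aleph_1$, two projections of corank $\aleph_1$ and of ranks $\aleph_0$ and $\aleph_1$ define weakly equivalent homomorphisms of $\mathbf{C}$, but their unitary orbits are at distance one.
\end{rem}

\section{\ref{B} implies \ref{A}}

\begin{theo}
Let $B$ be a unital $C^*$-algebra. If $D=\ell^\infty(\N,B)$ has Property \ref{B}, then $B$ has Property \ref{A}.
\end{theo}

\begin{pf}
Fix $\F$ and $\eps$. Let $\G_n$ be the set of products of at most $n$ elements of $\F\cup\F^*$, including the empty product $1$. We claim that $(\G,\delta)=(\G_n,1/n)$ works for some $n$.

Suppose not. Then for each $n$ there are a unital representation $\sigma_n$ of $B$ on a Hilbert space $\Hil_n$, a unit vector $\xi_n\in\Hil_n$ and a unitary $u_n\in\sigma_n(B)''$ with
$$
\|[u_n,\sigma_n(a)]\xi_n\|<1/n,\ \ a\in\G_n,
$$
for which no $h$ as in \ref{A} exists. By Kaplansky's density theorem there is a contraction $b_n\in B$ with $\|(\sigma_n(b_n)-u_n)\sigma_n(a)\xi_n\|<1/n$ for $a\in\G_n$. Hence
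\begin{equation}\label{e4}
\|\sigma_n(b_na)\xi_n-\sigma_n(a)u_n\xi_n\|<2/n,\ \ a\in\G_n.
\end{equation}

Let $\nu$ be a free ultrafilter on $\N$. The algebra $D$ acts on the ultraproduct of the spaces $\Hil_n$ along $\nu$ by
$$
\sigma((d_n))(\zeta_n)=(\sigma_n(d_n)\zeta_n).
$$
Regard $B$ as the constant sequences in $D$, and let $C$ be the linear span of $\bigcup_n\G_n$. Set $\xi=(\xi_n)$, $\eta=(u_n\xi_n)$ and $b=(b_n)$. By (\ref{e4}), $\sigma(bc)\xi=\sigma(c)\eta$ for all $c\in C$. So \ref{B} gives a self-adjoint $(h_n)\in D$ with $\|h_n\|\leq4$ and
$$
\sup_n\|[h_n,a]\|<\eps,\ \ a\in\F,\qquad\lim_{n\to\nu}\|\sigma_n(e^{ih_n})\xi_n-u_n\xi_n\|<\eps.
$$
For some $n$, then, $h_n$ satisfies the conclusion of \ref{A} for $(\sigma_n,\xi_n,u_n)$. This is a contradiction.
\end{pf}

\section{Property \ref{B} is universal}

Let $D,\sigma,C,\xi,\eta,b$ be as in \ref{B}, and put
$$
\vN=\sigma(D)'',\qquad\vQ=\vN\cap\sigma(C)'.
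$$
We first solve the problem in $\vN$, with exact commutation.

\begin{lem}\label{L}
For each $\eps>0$ there is a $k=k^*\in\vQ$ such that $\|k\|\leq4$ and $\|e^{ik}\xi-\eta\|<\eps$.
\end{lem}

\begin{pf}
Let $q$ be the projection onto the closed span of the vectors $y\sigma(c)\xi$ with $y\in\vN'$ and $c\in C$. This subspace is invariant under the $*$-algebras $\vN'$ and $\sigma(C)$, so $q\in\vQ$. The contraction $x=\sigma(b)q\in\vN$ satisfies
$$
xy\sigma(c)\xi=y\sigma(c)\eta,\ \ y\in\vN',\ c\in C.
$$
For $a\in C$ it follows that
$$
x\sigma(a)\,y\sigma(c)\xi=y\sigma(ac)\eta=\sigma(a)x\,y\sigma(c)\xi.
$$
Thus $x\sigma(a)$ and $\sigma(a)x$ agree on the range of $q$, and both vanish on its orthogonal complement. Hence $x\in\vQ$, and $\langle x\xi,\eta\rangle=\|\eta\|^2=1$.

By the Russo--Dye theorem, $x$ lies in the closed convex hull of $\U(\vQ)$. So some $v\in\U(\vQ)$ has $\mathrm{Re}\langle v\xi,\eta\rangle>1-\eps^2/2$, that is, $\|v\xi-\eta\|<\eps$. By the Borel functional calculus, $v=e^{ik}$ for a $k=k^*\in\vQ$ with $\|k\|\leq4$.
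\end{pf}

\begin{theo}
Every unital $C^*$-algebra has Property \ref{B}, and hence Property \ref{A}.
\end{theo}

\begin{pf}
Let $\F\subset C$ and $\eps$ be given, and take $k$ from \ref{L}. There is a central projection $z\in D^{**}$ such that the normal extension of $\sigma$ maps $D^{**}z$ isomorphically onto $\vN$. Let $\tilde k\in D^{**}z$ correspond to $k$. For $a\in C$, the commutator $[\tilde k,a]$ lies in $D^{**}z$ and corresponds to $[k,\sigma(a)]=0$. So $\tilde k$ commutes with $C$ in $D^{**}$.

By Kaplansky's theorem there is a net $(k_\lambda)$ of self-adjoint elements of $D$, of norm at most $4$, which converges $\sigma$-strongly to $\tilde k$. Then $[k_\lambda,a]\to0$ $\sigma$-weakly in $D^{**}$ for each $a\in\F$. This means that $([k_\lambda,a])_{a\in\F}$ tends to $0$ weakly in the Banach space $D^{\F}$. By the Hahn--Banach theorem, for each $\lambda$ there is a convex combination $h_\lambda$ of $\{k_\mu\mid\mu\geq\lambda\}$ with
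$$
\|[h_\lambda,a]\|<\eps,\ \ a\in\F.
$$
The net $(h_\lambda)$ is self-adjoint, is bounded by $4$, and still converges $\sigma$-strongly to $\tilde k$. Hence $\sigma(e^{ih_\lambda})\to e^{ik}$ strongly, and $h=h_\lambda$ is as required for large $\lambda$.
\end{pf}

\section{Applications}

For the corollaries we need the following case of Theorem 1.2 of \cite{CGNN}; see also the introduction of \cite{HW}.

\begin{theo}[Ciuperca, Giordano, Ng and Niu]\label{G}
Let $A$ be a separable $C^*$-algebra and $\M$ a $\sigma$-finite von Neumann algebra. Suppose that $A$ is nuclear or $\M$ is injective. Then two non-degenerate $*$-homomorphisms $A\to\M$ are weakly equivalent if and only if they have the same rank.
\end{theo}

\begin{pf}[Proof of Corollary \ref{P}]
The representations $\pi_1\alpha$ and $\pi_2$ are quasi-equivalent exactly when $\theta\pi_1\alpha=\pi_2$ for some isomorphism $\theta\colon\M_1\to\M_2$. Since a unitary conjugation can be absorbed into $\theta$, the first assertion follows from \ref{T} and \ref{G} applied to $\theta\pi_1$ and $\pi_2$.

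Now let $\M_1$ and $\M_2$ be isomorphic factors. Equality of ranks always implies equality of kernels. The converse holds in type III, where all non-zero projections are equivalent. It also holds in type I. Indeed, two irreducible representations with the same kernel either are unitarily equivalent, or have ranges containing no non-zero compact operator.

In type II, projections are classified by the trace. For a positive contraction $x$ with support $s(x)$ we have
$$
\Tr\,s(x)=\lim_n\Tr\,x^{1/n},\qquad\Tr\,x=\int_0^1\Tr\,s((x-t)_+)\,dt.
$$
So $\theta\pi_1$ and $\pi_2$ have the same rank exactly when $\Tr_{\M_2}\circ\theta\pi_1=\Tr_{\M_2}\circ\pi_2$ on $A_+$. This implies the stated proportionality, because $\Tr_{\M_2}\circ\theta$ is a multiple of $\Tr_{\M_1}$. Conversely, assume proportionality. In type II$_1$ the normalized traces give states of $A$, which must then be equal, and any $\theta$ will do. In type II$_\infty$ we have $\M_2\cong\vR\vt\B(\ell^2)$ by \cite{Con}. This factor has automorphisms scaling the trace by any positive constant, and we compose $\theta$ with a suitable one.
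\end{pf}

\begin{pf}[Proof of Corollary \ref{D}]
Part 1 follows from \ref{G} and \ref{V}.

For part 2, fix $k\geq2$ and write $\M$ as the tracial tensor product $\M\vt M_k\vt M_k\vt\cdots$. Let $s\colon\M\to\M$ be the endomorphism that shifts the matrix factors one place to the right. Let $p_n$ be a unitary implementing the cyclic permutation of the first $n$ matrix factors. Then $\|p_nxp_n^*-s(x)\|_2\to0$, and so also $\|x-p_n^*s(x)p_n\|_2\to0$, for all $x\in\M$. Thus $s$ and $\id$ are weakly equivalent on each separable $C^*$-subalgebra.

Given a finite $\F\subset\M$ and $\eps>0$, Theorem \ref{V} yields a $u\in\U(\M)$ with $\|us(a)u^*-a\|<\eps$ for $a\in\F$. The first matrix factor commutes with $s(\M)$. Its conjugate by $u$ is therefore a unital copy of $M_k$ whose unit ball commutes with $\F$ to within $2\eps$ in norm.

Adjoining countably many such copies and iterating, we enlarge any separable $C^*$-subalgebra to a separable unital one which contains approximately central unital copies of every $M_k$. The universal UHF algebra then embeds unitally in its central sequence algebra, and so is absorbed tensorially \cite[Theorem 2.2]{TW}.
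\end{pf}

We next return to states. For type III$_1$ we obtain homogeneity up to an arbitrarily small error in norm.

\begin{cor}
Let $A$ be a separable $C^*$-algebra. Let $\omega_1,\omega_2$ be states whose GNS representations have the same kernel and generate injective factors of type III$_1$. Then for each $\eps>0$ there is an $\alpha\in\AI(A)$ with $\|\omega_1\alpha-\omega_2\|<\eps$.
\end{cor}

\begin{pf}
By \cite{Haa2} we may identify the two factors with one factor $\M$. Write $\omega_r=\chi_r\pi_r$, where $\chi_r$ is a normal state of $\M$. By \ref{G} and \ref{T}, $\pi_1\beta=\Ad u\circ\pi_2$ for some $\beta\in\AI(A)$ and $u\in\U(\M)$. By \cite{CS}, the strong$^*$-open set of unitaries $v\in\M$ with $\|\chi_1\circ\Ad v-\chi_2\|<\eps$ is non-empty. By Kaplansky's theorem it contains $e^{i\pi_1(h)}u$ for some $h=h^*\in A$. Take $\alpha=\Ad e^{ih}\circ\beta$.
\end{pf}

For general states one cannot pass from unitary conjugacy in $\M$ to exact conjugacy under $\Aut(A)$. Let $A\subset\vR$ be the CAR algebra, with trace $\tau$, and let $e\in A$ and $f\in\vR\setminus A$ be projections of trace $1/2$. The states $2\tau(e\,\cdot)$ and $2\tau(f\,\cdot)$ are unitarily conjugate in $\vR$. But an automorphism $\alpha$ of $A$ carries the first to $2\tau(\alpha^{-1}(e)\,\cdot)$, which is never the second.

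For pure states, on the other hand, the theorem of \cite{KOS} can be sharpened. A flow $\gamma$ on $A$ is {\em approximately inner} if there are self-adjoint $H_n\in A$ such that $\Ad e^{itH_n}(a)\to\gamma_t(a)$ for each $a\in A$, uniformly for bounded $t$. The construction of such flows from almost central elements is due to Kishimoto \cite{K02}.

\begin{theo}
In Theorem \ref{T}, suppose that $\M$ is a factor and that $\pi_1,\pi_2$ are weakly equivalent and disjoint. Then there is an approximately inner flow $\gamma$ such that $\pi_1\gamma_1$ is unitarily conjugate to $\pi_2$.

If $\omega_1,\omega_2$ are any pure states of a separable $C^*$-algebra whose GNS representations have the same kernel, then $\omega_1\gamma_1=\omega_2$ for some approximately inner flow $\gamma$.
\end{theo}

\begin{pf}
We may assume that $A$ is unital. Run the proof of \ref{C} with $B=A$, $\phi_1=\phi_2=\id$ and $\sigma_r=\pi_r$. Set $H_{-1}=H_0=0$ and $H_n=h_n+H_{n-2}$. Since $H_{n-2}$ is known when $\E_n$ is chosen, we may require that $\phi_n(\E_n)$ contain $H_{n-2}$ and a $2^{-n}$-net of the compact set
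$$
\{\Ad e^{isH_{n-2}}(a_j)\mid|s|\leq n,\ j\leq n\}.
$$
Then $\|[h_n,x]\|<9\cdot2^{-n}$ for all $x$ in this set. By Duhamel's formula,
$$
\|\Ad e^{itH_n}(a_j)-\Ad e^{itH_{n-2}}(a_j)\|\leq9n2^{-n},\ \ |t|\leq n,\ j\leq n.
$$
So $\gamma^{(r)}_t=\lim_m\Ad e^{itH_{2m+r}}$ is an approximately inner flow for $r=1,2$. Moreover
$$
\|e^{iH_n}-e^{ih_n}e^{iH_{n-2}}\|\leq\|[h_n,H_{n-2}]\|<2^{-n}.
$$
Hence $u_{r,m+1}^*e^{iH_{2m+r}}$ converges in norm to a unitary $c_r$, and $\gamma^{(r)}_1=\psi_r\circ\Ad c_r$.

It follows that $\pi_1\gamma_1^{(1)}$ is unitarily conjugate to $\pi_2\gamma_1^{(2)}$. Since $\pi_1$ and $\pi_2$ are disjoint factor representations, there is an $r$ for which $\pi_r\gamma^{(r)}_1$ is disjoint from $\pi_r$. The homomorphisms $(\pi_1,\pi_2)$ and $(\pi_r,\pi_r\gamma_1^{(r)})$ of $A$ into $\M\oplus\M$ have dense ranges and are weakly equivalent. By \ref{T} there is a $\beta\in\AI(A)$ such that $\pi_1\beta$ and $\pi_2\beta$ are unitarily conjugate to $\pi_r$ and $\pi_r\gamma_1^{(r)}$ respectively. The flow $\gamma_t=\beta\gamma^{(r)}_t\beta^{-1}$ proves the first assertion.

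If $\omega_1$ and $\omega_2$ are equivalent, Kadison's transitivity gives an inner flow. Otherwise their GNS representations are disjoint, their ranges contain no non-zero compact operator, and they are weakly equivalent in $\B(\ell^2)$ by Voiculescu's theorem. So there is an approximately inner flow $\gamma$ with $\omega_1\gamma_1$ equivalent to $\omega_2$. Transitivity for two inequivalent irreducible representations gives a $v\in\U(A)$ with $\omega_1\circ\Ad v=\omega_1$ and $\omega_2\circ\Ad v=\omega_1\gamma_1$. The flow $\Ad v\circ\gamma_t\circ\Ad v^*$ is as required.
\end{pf}

Finally we let one of the two ranges be arbitrary. For earlier work on representations and endomorphisms of nuclear $C^*$-algebras, see \cite{K03}.

\begin{theo}
Let $A$ and $\M$ be as in \ref{T}. Let $\pi_1,\pi_2\colon A\to\M$ be weakly equivalent, and suppose that $\pi_1$ has $\sigma$-weakly dense range. Then $\pi_1\alpha=\Ad w\circ\pi_2$ for some $w\in\U(\M)$ and some endomorphism $\alpha=\lim_{t\to\infty}\Ad u_t$ of $A$, where $(u_t)$ is a norm-continuous path in $\U(A)$.
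\end{theo}

\begin{pf}
We may assume that $A$ is unital. Let $\Omega$ and $(a_j)$ be as in section 2. Take $(\G_n,\delta_n)$ from \ref{A} for $(\{a_1,\dots,a_n\},2^{-n-1})$, with $\G_n$ increasing, $a_n\in\G_n$, and $\delta_n$ decreasing to $0$. By \ref{V} there are $y_n\in\U(\M)$ with
$$
\|y_n\pi_1(a)y_n^*-\pi_2(a)\|<\delta_n/2,\ \ a\in\G_n.
$$
Then $z_n=y_n^*y_{n+1}$ satisfies $\|[z_n,\pi_1(a)]\|<\delta_n$ for $a\in\G_n$.

Put $u_0=u_1=1$, and $u_t=1$ in between. Given $u_n\in\U(A)$ with $n\geq1$, set $w_n=\pi_1(u_n)y_n^*$. Applying \ref{A} to $\pi_1\oplus\pi_1$ as in \ref{S}, we find $h_n=h_n^*\in A$ such that $\|[h_n,a_j]\|<2^{-n}$ for $j\leq n$ and
$$
\|(\pi_1(e^{ih_n})-z_n)y_{n+1}^*\xi\|<2^{-n},\ \ \xi\in\{\Omega,\,w_n^*\Omega\}.
$$
Let $u_t=u_ne^{i(t-n)h_n}$ for $t\in[n,n+1]$. Then $\Ad u_t$ converges pointwise to an endomorphism $\alpha$. From the identities
\begin{eqnarray*}
w_{n+1}-w_n&=&\pi_1(u_n)(\pi_1(e^{ih_n})-z_n)y_{n+1}^*,\\
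w_{n+1}^*-w_n^*&=&w_{n+1}^*(w_n-w_{n+1})w_n^*
\end{eqnarray*}
we see that $(w_n\Omega)$ and $(w_n^*\Omega)$ are Cauchy. So $w_n$ converges in the strong$^*$ topology to a unitary $w$. Letting $n\to\infty$ in $\pi_1(u_nau_n^*)=w_ny_n\pi_1(a)y_n^*w_n^*$ gives $\pi_1\alpha(a)=w\pi_2(a)w^*$.
\end{pf}

\small
\medskip
\noindent{\bf Correction to Remark \ref{R2}(a).} The construction sketched there is incomplete and should be disregarded; in particular we make no claim about non-separable $A$ with $\M=\B(\Hil)$ and $\Hil$ separable. The statement in the introduction that separability of $A$ is needed means only that the pure state theorem contained in \ref{T} fails for simple non-separable $C^*$-algebras, as shown in \cite{KOS,Far}. No other result of the paper uses that remark.

\end{document}
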